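\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\def\a{\alpha}
\def\b{\beta}
\def\ga{\gamma}
\def\ka{\kappa}
\def\ep{\epsilon}
\def\om{\omega}
\def\Om{\Omega}
\def\pa{\partial}
\def\les{\lesssim}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\N{\mathcal{N}}
\def\F{\mathcal{F}}
\def\cD{\mathcal{D}}
\def\cM{\mathcal{M}}
\def\out{\mathrm{out}}
\def\one{\mathbf{1}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]

\begin{document}

\title{The sharp power for linear decay of defocusing semilinear wave systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when all large solutions of defocusing semilinear wave systems in $\R^{1+3}$ decay as fast as small ones. For $\frac{1+\sqrt{17}}{2}\leq p<3$, endpoint included, every solution with smooth compactly supported data decays at John's rate. For $1+\sqrt2<p<\frac{1+\sqrt{17}}{2}$ this is false. There are potentials, as close as we like to the pure power in any $C^k$ norm, and smooth compactly supported data, whose solution is asymptotically self-similar and does not scatter in the critical Sobolev space. The large data threshold for systems is therefore Yang's exponent and not the Strauss exponent. With weighted data we obtain counterexamples up to Yang's exponent in every dimension $d\geq 3$. They are built on a self-similar relativistic flow containing a rarefaction shock.
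\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the long time behavior of large solutions $\phi:\R^{1+d}\to\R^m$ of
\begin{equation}
\label{eq:NLW}
\Box\phi=\nabla G(\phi),\quad \phi(0,x)=\phi_0(x),\quad \pa_t\phi(0,x)=\phi_1(x),
\end{equation}
where $\Box=-\pa_t^2+\Delta$. Here $G$ is a \emph{defocusing potential of power $p$}: it is smooth and positive on $\R^m\setminus\{0\}$, and homogeneous of degree $p+1$. The model is the pure power $G_0(z)=\frac{1}{p+1}|z|^{p+1}$, which gives $\Box\phi=|\phi|^{p-1}\phi$.

For small compactly supported data in $\R^{1+3}$, John \cite{John} proved that the nonlinearity is a perturbation as soon as $p$ exceeds the Strauss exponent $1+\sqrt2$. For $1+\sqrt2<p<3$ his estimate is
\begin{equation}
\label{eq:John}
|\phi(t,x)|\leq C(1+t+|x|)^{-1}(1+|t-|x||)^{-(p-2)},
\end{equation}
and this rate is generically attained \cite{SBCR}. For large data, global existence goes back to J\"orgens \cite{Jorgens}. Pointwise decay for $3\leq p<5$ is due to Strauss \cite{Strauss}, von Wahl \cite{Wahl} and Bieli--Szpak \cite{BS}, and Pecher \cite{Pecher} obtained weaker rates for some $p<3$. Using the method of Dafermos--Rodnianski \cite{DR}, Yang \cite{Yang1} showed that large solutions decay like linear waves when $p>\frac{1+\sqrt{17}}{2}$. In \cite{Yang2} he proved scattering in the critical Sobolev space for weighted data in every dimension $d\geq3$, for energy subcritical powers
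\[
p>p(d)=\frac{1+\sqrt{d^2+4d-4}}{d-1}.
\]
Note that $p(3)=\frac{1+\sqrt{17}}{2}$. Smaller powers were studied by Wei--Yang \cite{WY}.

These results are stated for the scalar equation, but the multiplier identities behind them use only the positivity and the homogeneity of the potential. The exponent $p(d)$ is strictly larger than the Strauss exponent $p_S(d)$, the positive root of $(d-1)p^2-(d+1)p-2$. It arises when two restrictions on a weight become incompatible, so it looks like a defect of the method. Indeed it is conjectured in \cite[Remark 6]{Yang2} that the scattering result persists for $p>1+\frac4d$.

We show that for defocusing systems the exponent $p(3)$ is the true threshold.

\begin{Thm}
\label{thm:main}
Let $d=3$.
\begin{itemize}
\item[1.] Let $\frac{1+\sqrt{17}}{2}\leq p<3$. For every defocusing potential of power $p$ and all smooth compactly supported data, the solution of \eqref{eq:NLW} satisfies \eqref{eq:John} for $t\geq0$. The constant depends on $G$ and on the data.
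\item[2.] Let $1+\sqrt2<p<\frac{1+\sqrt{17}}{2}$, $k_0\in\mathbb N$ and $\ep>0$. There exist $m$, a defocusing potential $G$ of power $p$ on $\R^m$ with
\begin{equation}
\label{eq:close}
\sup_{|z|=1}\|D^i(G-G_0)(z)\|\leq\ep,\quad 0\leq i\leq k_0,
\end{equation}
and smooth, radial, compactly supported data, whose solution satisfies
\[
C^{-1}\leq (t+|x|)(t-|x|)^{\frac{3-p}{p-1}}|\phi(t,x)|\leq C\quad\text{whenever } t-|x|\geq C.
\]
\end{itemize}
\end{Thm}

The norms in \eqref{eq:close} are operator norms. In the range of part 2 we have $\frac{3-p}{p-1}<p-2$, so \eqref{eq:John} fails. At a fixed point $x$ the solution decays exactly like $t^{-\frac{2}{p-1}}$, instead of $t^{1-p}$.

The same phenomenon occurs in all dimensions. Define the weighted energy
\[
\mathcal E_\ga=\int_{\R^d}(1+|x|)^\ga\big(|\nabla\phi_0|^2+|\phi_1|^2+|\phi_0|^{p+1}\big)dx.
\]

\begin{Thm}
\label{thm:alld}
Let $d\geq3$, $p_S(d)<p<p(d)$, $k_0\in\mathbb N$ and $\ep>0$. There exist a defocusing potential of power $p$ satisfying \eqref{eq:close} and a radial $C^2$ solution of \eqref{eq:NLW} on $\{t\geq0\}$ with the following properties. The energy $\mathcal E_\ga$ is finite for all $\ga<(d-1)(p-1)-1$, and
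\[
C^{-1}\leq(1+t+|x|)^{\frac{d-1}{2}}(1+t-|x|)^{\frac{2}{p-1}-\frac{d-1}{2}}|\phi(t,x)|\leq C\quad\text{for } |x|\leq t.
\]
\end{Thm}

Since $p>p_S(d)$, this range of $\ga$ goes beyond the scale invariant weight $\frac{4}{p-1}-d+2$, which is the lower bound required in \cite{Yang2}.

\begin{Cor}
\label{cor:scattering}
The solutions in part 2 of Theorem \ref{thm:main} and in Theorem \ref{thm:alld} have infinite critical norm $\|\phi\|_{L^{(d+1)(p-1)/2}(\{t\geq0\})}$. They do not scatter in $\dot H^{s_p}\times\dot H^{s_p-1}$, where $s_p=\frac d2-\frac{2}{p-1}$. For $d=3$ and $1+\sqrt2<p<3$, the critical norm is finite for all defocusing potentials and all smooth compactly supported data if and only if $p\geq\frac{1+\sqrt{17}}{2}$.
\end{Cor}

Some comments are in order.

\begin{Remark}
We do not decide what happens for the exact pure power, scalar or vector valued, when $p_S(d)<p<p(d)$. Our number $m$ of components is large and depends on $p$, $d$, $k_0$ and $\ep$. What the theorems show is that the conjecture of \cite{Yang2} is false for systems in every dimension. Any proof of it for the pure power must break down under arbitrarily small smooth perturbations of the potential in a larger target. In particular convexity cannot help, since $G$ is strictly convex when $k_0\geq2$ and $\ep$ is small.
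\end{Remark}

\begin{Remark}
The solutions in part 2 of Theorem \ref{thm:main} are $O(t^{-1})$ inside the light cone. What fails is the improved decay away from the cone. The estimate of \cite{Yang1} has the factor $(1+|t-|x||)^{-\frac{\ga_0-1}{2}}$ with $\ga_0>\frac{4}{p-1}-1$, and our solutions violate it for every such $\ga_0$. Small data for the same potential still satisfy \eqref{eq:John}.
\end{Remark}

\begin{Remark}
For $m=1$ and $p>\frac{1+\sqrt{17}}{2}$, part 1 of Theorem \ref{thm:main} can be deduced from \cite{Yang1} by John's iteration. The endpoint is not covered by \cite{Yang1}. We give a short direct proof for the whole range.
\end{Remark}

Let us describe the ideas of the proof. For part 1 we follow the scheme of \cite{Yang1}, which in turn draws on Eardley--Moncrief \cite{EM}: a weighted flux through backward light cones is inserted in the representation formula. We use a multiplier with the limiting weight $p-1$, as was done for $p\leq2$ in \cite{WY}. At the endpoint this gives only a scale invariant bound. The missing smallness comes from a coercive spacetime integral.

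The counterexamples come from fluid mechanics. Rapidly oscillating complex solutions of the defocusing equation are formally described by the relativistic Euler equations, with pressure equal to $\ell^{-1}$ times the energy density, where $\ell=\frac{p+3}{p-1}$. This correspondence was used by Shao--Wei--Zhang \cite{SWZ} and Buckmaster--Chen \cite{BC} to prove supercritical blow up, following \cite{MRRS}. We apply it at timelike infinity.

Consider a radial flow with the scaling of the wave equation, and let $V$ be its velocity relative to the rays from the origin. The flow which is regular at the center is subsonic, and its velocity $V_-$ increases to $\frac{\ell-d}{d-1}$. A solution without incoming radiation must instead be supersonic near the light cone, with velocity $V_+<1$ tending to $1$. The two flows can be joined by a shock where the Rankine--Hugoniot condition $\ell V_-V_+=1$ holds. This happens somewhere precisely when
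\[
\ell\cdot\frac{\ell-d}{d-1}>1,\quad\text{that is,}\quad p<p(d).
\]
The shock is a rarefaction shock. It is forbidden in a real gas, but the wave equation is reversible and has no entropy condition.

To turn this picture into an exact solution, we split the fluid into many streams which cross the sonic speed one at a time. A stream has to change its frequency as it crosses. It does so by passing its amplitude along a long ladder of neighboring harmonics, and this requires only a small change of the potential. The device of choosing the solution first and the potential afterwards is due to Tao \cite{Tao}, who used it for supercritical blow up. Finally, a stable manifold argument produces compactly supported data.

Section 2 fixes the notation, and Section 3 proves part 1 of Theorem \ref{thm:main}. In Section 4 we construct the flow, and in Section 5 the self-similar solution and its potential. Section 6 proves part 2 of Theorem \ref{thm:main}. Section 7 proves Theorem \ref{thm:alld} and the corollary.

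\section{Preliminaries and notations}
We write $x=r\om$ with $r=|x|$, and $u=\frac{t-r}{2}$, $v=\frac{t+r}{2}$. Set
\[
a=\frac{2}{p-1},\quad b=\frac{d-1}{2},\quad \a=a-b,\quad \ka=b(p-1)-1,\quad \ell=\frac{p+3}{p-1}.
\]
When $d=3$ we have $\a=\frac{3-p}{p-1}$ and $\ka=p-2$. From the identity $\a(p-1)=1-\ka$ one checks that
\begin{equation}
\label{eq:range}
\begin{split}
p>p_S(d)&\iff\ka>\a\iff p\a<1\iff p\ka>1,\\
p<p(d)&\iff\ka<2\a\iff\ell\a>b.
\end{split}
\end{equation}
If $p\a<1$ then $b=a-\a>\frac{p+1}{p-1}\a$, and $(\frac{p+1}{p-1})^2>\ell$. Hence for $p_S(d)<p<p(d)$,
\begin{equation}
\label{eq:sub}
0<\a<\ka<1,\qquad \ell^{-1}<\a/b<\ell^{-1/2}.
\end{equation}

For $d=3$ and $2<p<3$, smooth compactly supported data give a unique global $C^2$ solution, with finite speed of propagation. The argument of \cite{Jorgens} applies to systems; see the introduction of \cite{Tao}.

The notation $A\les B$ means $A\leq CB$, where $C$ is independent of the point under consideration. We write $A\sim B$ if also $B\les A$. We will often use that
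\begin{equation}
\label{eq:int}
\int_{u_0}^{v_0}v^{-s}dv\les\frac{v_0-u_0}{v_0}u_0^{1-s},\qquad s>1,\quad 0<u_0<v_0.
\end{equation}

\section{Weighted energy estimates and decay for $p\geq\frac{1+\sqrt{17}}{2}$}
In this section $d=3$ and $\frac{1+\sqrt{17}}{2}\leq p<3$, so that $\ka\geq2\a$. Translate time so that the data are given at $t=T_0$ and the solution is supported in $\{u\geq1\}$. All regions are intersected with $\{t\geq T_0\}$.

Let $q=(t_0,x_0)$ have null coordinates $u_0,v_0$ and $r_0=|x_0|>0$. Let $(\theta,\varphi)$ be spherical coordinates with axis $x_0$. The backward light cone $\N^-(q)$ is given by
\[
\cos\theta=c(u,v):=1-\frac{2(u_0-u)(v_0-v)}{rr_0},\qquad u\leq u_0\leq v\leq v_0.
\]
With $d\nu=r_0^{-1}du\,dv\,d\varphi$, the representation formula gives
\begin{equation}
\label{eq:rep}
|\phi(q)|\les|\phi^{lin}(q)|+\int_{\N^-(q)}r|\phi|^p\,d\nu.
\end{equation}
The free wave $\phi^{lin}$ is $O(v^{-1})$ and vanishes for large $u$.

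\begin{Prop}
\label{prop:flux}
Let $w=v^{p-1}(u_0-u)(v_0-u)$. Then $\int_{\N^-(q)}w|\phi|^{p+1}d\nu\les1$. For fixed $0<\eta<\frac12$, the same integral over
\[
\N_\eta=\N^-(q)\cap\{u\geq\eta u_0,\ v\leq u_0/\eta\}
\]
tends to $0$ as $u_0\to\infty$, uniformly in $q$.
\end{Prop}
\begin{proof}
The function $\psi=r\phi$ solves $\psi_{uv}=r^{-2}\Delta_\om\psi-r^{1-p}\nabla G(\psi)$. Put $e=r^{-2}|\nabla_\om\psi|^2+2r^{1-p}G(\psi)$. Let $X=f\pa_v+g\pa_u$, where $f\geq g\geq0$ are functions of $u,v$. Multiplying the equation by $2X\psi$ gives
\[
\pa_uP^u+\pa_vP^v+\operatorname{div}_\om P^\om+B[X]=0,
\]
where $P^u=f|\psi_v|^2+ge$, $P^v=g|\psi_u|^2+fe$, $P^\om=-2r^{-2}\langle X\psi,\nabla_\om\psi\rangle$ and
\begin{align*}
B[X]={}&-f_u|\psi_v|^2-g_v|\psi_u|^2+\Big(\frac{2(f-g)}{r}-f_v-g_u\Big)r^{-2}|\nabla_\om\psi|^2\\
&+\Big(\frac{(p-1)(f-g)}{r}-f_v-g_u\Big)2r^{1-p}G(\psi).
\end{align*}
Integrate over the past of $q$ with the measure $du\,dv\,d\om$. The outflow through $r=0$ has density $(f-g)|\phi|^2\geq0$. The outflow through the cone has density $c_uP^u+c_vP^v-P^\om\cdot\nabla_\om\cos\theta$ with respect to $du\,dv\,d\varphi$, and
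\[
c_u=\frac{2(v_0-v)(v-u_0)}{r^2r_0},\quad c_v=\frac{2(u_0-u)(v_0-u)}{r^2r_0},\quad|\nabla_\om\cos\theta|^2=1-c^2=r^2c_uc_v.
\]
By the Cauchy--Schwarz inequality this density is at least $2fc_vr^{1-p}G(\psi)$. Therefore
\begin{equation}
\label{eq:energy}
4\int_{\N^-(q)}f(u_0-u)(v_0-u)G(\phi)\,d\nu+\iint B[X]\leq\text{(flux of $X$ through $t=T_0$)},
\end{equation}
where the double integral is over the past of $q$.

Take $f=v^{p-1}-\delta uv^{p-2}$ and $g=\delta u^2v^{p-3}$ with $\delta>0$ small. Then
\[
(p-1)(f-g)-r(f_v+g_u)=(p-1+O(\delta))uv^{p-2},
\]
and consequently
\[
B[X]\gtrsim v^{p-2}|\psi_v|^2+u^2v^{p-4}|\psi_u|^2+r^{-1}uv^{p-2}e.
\]
The right side of \eqref{eq:energy} is bounded independently of $q$. This proves the first claim, and shows that $B[X]$ is integrable on $\{t\geq T_0\}$.

Next apply \eqref{eq:energy} to $\chi(u/u_0)\chi(v/u_0)X$, where $0\leq\chi\in C_c^\infty(0,\infty)$ equals $1$ on $[\eta,1/\eta]$. For large $u_0$ the initial flux vanishes. On the support of the cutoff $u\sim v\sim u_0$, so the new bulk term is bounded in absolute value by $C_\eta B[X]$. The flux through $\N_\eta$ is thus at most $C_\eta\iint_{u\geq c_\eta u_0}B[X]$, which tends to $0$.
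\end{proof}

\begin{proof}[Proof of part 1 of Theorem \ref{thm:main}]
Let $\cM_\b=\sup_{t\leq T}vu^\b|\phi|$, which is finite for each $T$. The bounds below do not depend on $T$.

We first bound $\cM_\a$. Fix $\frac{p-1}{2}<\mu<1$. For $\N'\subset\N^-(q)$, H\"older's inequality gives
\[
\int_{\N'}r|\phi|^pd\nu\leq\Big(\int_{\N'}w|\phi|^{p+1}d\nu\Big)^{\frac{\mu}{1+\mu}}\Big(\int_{\N^-(q)}r^{1+\mu}w^{-\mu}|\phi|^{p-\mu}d\nu\Big)^{\frac{1}{1+\mu}}.
\]
Since $\frac{r}{v_0-u}\leq\frac{v}{v_0}$, the last integrand is at most
\[
\cM_\a^{p-\mu}v_0^{-\mu}v^{-s}(u_0-u)^{-\mu}u^{-\a(p-\mu)},\qquad s=p-1-(3-p)\mu>2p-4>1.
\]
By \eqref{eq:int} and $p\a<1$, its integral is bounded by a multiple of $\cM_\a^{p-\mu}(v_0u_0^\a)^{-1-\mu}u_0^{-\mu(\ka-2\a)}$. As $\ka\geq2\a$ and $u_0\geq1$, we obtain
\begin{equation}
\label{eq:holder}
v_0u_0^\a\int_{\N'}r|\phi|^pd\nu\les\cM_\a^{\frac{p-\mu}{1+\mu}}\Big(\int_{\N'}w|\phi|^{p+1}d\nu\Big)^{\frac{\mu}{1+\mu}}.
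\end{equation}
The exponent of $\cM_\a$ is less than $1$. So \eqref{eq:rep} and Proposition \ref{prop:flux} yield $\cM_\a\les1$.

It follows that $r|\phi|^p\les v^{1-p}u^{-p\a}$. Hence the complement of $\N_\eta$ contributes $O(\eta^{\ka-\a}v_0^{-1}u_0^{-\a})$ to \eqref{eq:rep}. By \eqref{eq:holder} and Proposition \ref{prop:flux}, the set $\N_\eta$ contributes $o(v_0^{-1}u_0^{-\a})$. Thus $vu^\a|\phi|\to0$ uniformly as $u\to\infty$.

Now fix $\frac1p<\b<\ka$. For any $\ep>0$ there is $U$ such that
\[
r|\phi|^p\leq\ep\cM_\b v^{1-p}u^{\ka-1-\b}+Cv^{1-p}\one_{\{1\leq u\leq U\}}.
\]
Then \eqref{eq:rep} and \eqref{eq:int} give $\cM_\b\leq C\ep\cM_\b+C_U$, so that $\cM_\b\les1$. Finally $u^{-p\b}$ is integrable on $[1,\infty)$, and one more use of \eqref{eq:rep} gives $|\phi|\les v^{-1}u^{-\ka}$. This is \eqref{eq:John}.
\end{proof}

\section{Self-similar flows with a rarefaction shock}
In this section and the next, $d\geq3$ and $p_S(d)<p<p(d)$. In the cone $\{r<t\}$ we write $t=e^\tau\cosh y$ and $r=e^\tau\sinh y$. Primes denote derivatives in $y$.

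\subsection{The profile equation}
We first introduce the ladder of harmonics. Let $\chi(x)=\exp(-\frac{1}{4-x^2})$ for $|x|<2$ and $\chi(x)=0$ otherwise. Put
\[
\chi_k(x)=\frac{\chi(k-x)}{\big(\sum_{i\in\mathbb Z}\chi(i-x)^2\big)^{1/2}},\qquad\lambda(x)=\Big(\sum_{k\in\mathbb Z}k^2\chi_k(x)^2\Big)^{1/2}.
\]
The derivative of $\sum k\chi_k^2$ is the covariance of two strictly increasing functions of $k$, because $\log\chi$ is strictly concave. It is therefore positive, and it is periodic. Hence for large $x$ we have $\lambda(x)=x+O(1)$ and $d\lambda/dx\geq c>0$, and all derivatives of $\lambda$ are bounded.

For a large integer $N$ and for $\nu$ in a fixed compact subset of $(0,\infty)$, define
\[
n_k=\frac{k}{\lambda(N+\frac12)},\qquad\lambda(x(\nu))=\nu\lambda(N+\tfrac12),\qquad A_k(\nu)=\chi_k(x(\nu)).
\]
Then
\begin{equation}
\label{eq:packet}
\sum_kA_k(\nu)^2=1,\qquad\sum_kn_k^2A_k(\nu)^2=\nu^2,\qquad|\pa_\nu^ix(\nu)|\leq C_iN^i\quad(i\geq1).
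\end{equation}
Moreover $A_k(\nu)>0$ exactly when $|k-x(\nu)|<2$. For $\nu$ close to $1$ this means $N-1\leq k\leq N+2$.

The target space is $\C^M=\R^{2M}$, with the real inner product. Its coordinates $z_\iota$ are indexed by $\iota=(j,k,l)$. Here $1\leq j\leq K$, $|l|\leq L$, and $k$ runs over a finite set of positive integers containing all those within distance $3$ of the values $x(\nu)$. The coordinates with a given $j$ form the $j$-th \emph{stream}. The torus $\T^K$ acts by $z_{jkl}\mapsto e^{ik\vartheta_j}z_{jkl}$. Let $(\Om z)_\iota=n_kz_\iota$, and let $\Om_j$ be $\Om$ followed by the projection onto the $j$-th stream.

Suppose that $G$ is $\T^K$-invariant, and let $h>0$. Put $\Delta_y=\pa_y^2+2b\coth y\,\pa_y$. On radial functions $e^{2\tau}\Box=b^2-(\pa_\tau+b)^2+\Delta_y$. Hence
\begin{equation}
\label{eq:ansatz}
\phi_*=h^{-a}e^{-a\tau}e^{i\tau\Om/h}g(y)
\end{equation}
solves the wave equation if and only if
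\begin{equation}
\label{eq:profile}
\F[g]:=h^2(\Delta_y+b^2-\a^2)g+\Om^2g+2ih\a\Om g=\nabla G(g).
\end{equation}

Call a vector field $F(y)$ along a curve $g(y)$ \emph{admissible} if
\[
\langle F,i\Om_jg\rangle=0\quad(1\leq j\leq K),\qquad\langle F,g\rangle'=(p+1)\langle F,g'\rangle.
\]
The gradient of any invariant function of degree $p+1$ is admissible. Admissibility is preserved when $(g,F)$ is replaced by $(\rho\,\vartheta\cdot g,\ \rho^p\,\vartheta\cdot F)$, for any $\rho(y)>0$ and $\vartheta(y)\in\T^K$.

We write the profile in the form
\begin{equation}
\label{eq:polar}
g_\iota=R_\iota e^{-i\vartheta_\iota},\qquad\vartheta_\iota'=h^{-1}n_kV_j+\xi_\iota,\qquad\sum_{k,l}n_kR_\iota^2\xi_\iota=0\ \text{ for each }j,
\end{equation}
with real $R_\iota$. We call $V_j$ the velocity of the $j$-th stream. Define
\[
S=\sum_\iota R_\iota^2,\qquad E_j=\sum_{k,l}n_k^2R_\iota^2,\qquad J_j=V_jE_j,\qquad\Theta=\sum_\iota\big((R_\iota')^2+R_\iota^2\xi_\iota^2\big).
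\]

\begin{Lem}
\label{lem:euler}
The field $\F[g]$ is admissible along $g$ if and only if
\begin{equation}
\label{eq:flow}
\begin{split}
&J_j'+2b\coth y\,J_j=2\a E_j\qquad(1\leq j\leq K),\\
&\Pi'+2b\coth y\sum_jV_j^2E_j-2\a\sum_jJ_j=h^2Z,\qquad\Pi:=\sum_j\frac{1+\ell V_j^2}{\ell+1}E_j,
\end{split}
\end{equation}
where
\[
Z=Z[S,\Theta]=\tfrac{1}{p+1}\big(\tfrac12\Delta_yS+(b^2-\a^2)S-\Theta\big)'-\tfrac12\Theta'-2b\coth y\,\Theta-\tfrac12(b^2-\a^2)S'.
\]
\end{Lem}
\begin{proof}
From \eqref{eq:polar} we have $h\langle g',i\Om_jg\rangle=-J_j$ and $h^2|g'|^2=\sum V_j^2E_j+h^2\Theta$. Therefore
\begin{align*}
\langle\F,i\Om_jg\rangle&=-h\big(J_j'+2b\coth y\,J_j-2\a E_j\big),\\
\langle\F,g\rangle&=\sum(1-V_j^2)E_j+h^2\big(\tfrac12\Delta_yS+(b^2-\a^2)S-\Theta\big),\\
\langle\F,g'\rangle&=\big(\tfrac12\pa_y+2b\coth y\big)h^2|g'|^2+\tfrac12\sum E_j'-2\a\sum J_j+\tfrac12h^2(b^2-\a^2)S'.
\end{align*}
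It remains to use $\frac12-\frac{1}{p+1}=\frac{1}{\ell+1}$.
\end{proof}

On an interval where all the velocities equal $V>0$, the ratios of the $E_j$ are constant. With $E=\sum E_j$, the system \eqref{eq:flow} then reduces to
\begin{equation}
\label{eq:single}
\begin{split}
&(1-V^2)E'+(\ell-1)VV'E=(\ell+1)h^2Z,\\
&\frac{1-\ell V^2}{1-V^2}V'=2\a-2bV\coth y-\frac{(\ell+1)h^2VZ}{(1-V^2)E}.
\end{split}
\end{equation}
When $h=0$, the first equation says that $E$ is proportional to $(1-V^2)^{\frac{2}{p-1}}$.

\subsection{The solution near the light cone}
Define
\[
G^\out(z)=\frac{1}{p+1}\Big(\sum_\iota m_\iota|z_\iota|^2\Big)^{\frac{p+1}{2}},\qquad
m_\iota=\begin{cases}n_k^2-hNn_k\,l/L,&N-1\leq k\leq N+2,\\1,&\text{otherwise}.\end{cases}
\]
The term in $l$ will make the relative phases of the components rotate.

\begin{Lem}
\label{lem:outer}
There exist $y_1$ and a solution $(V_+,E_+)$ of \eqref{eq:single} with $h=0$ on $[y_1,\infty)$, depending only on $p$ and $d$, such that
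\[
\ell^{-1/2}<V_+<1,\qquad1-V_+^2=E_+^{\frac{p-1}{2}}\sim e^{-2\ka y},
\]
and such that the following holds. For all $K,L$, all large $N$ and all sufficiently small $h$, the equation $\F[g]=\nabla G^\out(g)$ has a solution $g^\out$ on $[y_1,\infty)$. Its $K$ streams are identical, and $g^\out_\iota=0$ unless $N-1\leq k\leq N+2$. For these $k$, as $h\to0$,
\[
\frac{R^\out_\iota}{\sqrt{E_+}}\to\frac{A_k(1)}{\sqrt{K(2L+1)}},\qquad V^\out\to V_+,\qquad e^{2\ka y}\Big(\xi^\out_\iota-\frac{Nl}{L}\,\frac{1-V_+^2}{2V_+}\Big)\to0,
\]
uniformly on $[y_1,\infty)$ together with all derivatives. Moreover $f=(\sinh y)^bg^\out$ satisfies
\begin{equation}
\label{eq:outgoing}
|f|\sim e^{\a y},\qquad|hf'-(h\a-i\Om)f|\les e^{-2\ka y}|f|.
\end{equation}
\end{Lem}
\begin{proof}
Let $W=(\sum m_\iota|g_\iota|^2)^{\frac{p-1}{2}}$ and $c_d=b(b-1)$. The equation is
\[
h^2f_\iota''=\big((h\a-in_k)^2+m_\iota W+h^2c_d\sinh^{-2}y\big)f_\iota.
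\]
Write $hf_\iota'/f_\iota=h\a-in_k(1-\eta_\iota)$. Then
\begin{equation}
\label{eq:riccati}
2\eta_\iota+\frac{ih}{n_k}(\eta_\iota'+2\a\eta_\iota)=\eta_\iota^2+n_k^{-2}\big(m_\iota W+h^2c_d\sinh^{-2}y\big).
\end{equation}
With $V_\iota=1-\operatorname{Re}\eta_\iota$, the imaginary part of this equation is
\begin{equation}
\label{eq:imag}
2n_kV_\iota\operatorname{Im}\eta_\iota=h\big(V_\iota'-2\a(1-V_\iota)\big).
\end{equation}
Hence $(V_\iota|f_\iota|^2)'=2\a|f_\iota|^2$, and we may normalize
\[
|f_\iota|^2=c_\iota e^{2\a y}B_\iota,\qquad c_\iota=\frac{A_k(1)^2}{K(2L+1)},\qquad B_\iota=V_\iota^{-1}\exp\Big(2\a\int_y^\infty(1-V_\iota^{-1})\Big).
\]
Note that $\sum m_\iota c_\iota=1$. We obtain
\begin{equation}
\label{eq:W}
W=2^{\ka+1}e^{-2\ka y}(1-e^{-2y})^{-\ka-1}\Big(\sum m_\iota c_\iota B_\iota\Big)^{\frac{p-1}{2}}.
\end{equation}
Conversely, a decaying solution of \eqref{eq:riccati} and \eqref{eq:W} gives a solution $f$.

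We solve this system in the Banach algebra of series $\sum c_{\imath\jmath}e^{-2(\ka\imath+\jmath)y}$, with $\imath,\jmath\geq0$ and $c_{00}=0$, normed by $\sum|c_{\imath\jmath}|e^{-2(\ka\imath+\jmath)(y_1-1)}$. Integration from infinity is bounded on this algebra. The operator on the left of \eqref{eq:riccati} multiplies each coefficient by a number with real part $2$. Its inverse thus has norm at most $\frac12$, and converges strongly to $\frac12$ as $h\to0$.

By \eqref{eq:W}, on a fixed small ball $W$ is a Lipschitz function of $(\eta_\iota)$. Its size and its Lipschitz constant are $O(e^{-2\ka y_1})$, uniformly in $K,L,N$ when $h$ is small. So for large $y_1$ we have a uniform contraction. The fixed point is independent of $j$ and converges as $h\to0$. At $h=0$ it is real and independent of $\iota,K,L,N$. This defines $V_+=1-\eta$ and $E_+=\sum n_k^2|g_\iota|^2$, which have the stated properties.

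Convergence in the algebra implies convergence of all derivatives on $[y_1,\infty)$, with the weight $e^{2\ka y}$. In this sense \eqref{eq:imag} gives $\operatorname{Im}\eta_\iota=O(h)$. The real part of \eqref{eq:riccati} then gives
\[
1-V_\iota^2=\Big(1-\frac{hNl}{n_kL}\Big)W+O(h^2).
\]
Now $V^\out$ is the mean of the $V_\iota$ with weights $n_k^2R_\iota^2$, and $\xi_\iota^\out=n_k(V_\iota-V^\out)/h$. The limiting weights are even in $l$, so the limit of $\xi^\out_\iota$ follows. Finally \eqref{eq:outgoing} holds because $\eta_\iota=O(e^{-2\ka y})$.
\end{proof}

\subsection{The shock}
The next lemma is the place where $p<p(d)$ is essential.

\begin{Lem}
\label{lem:shock}
After enlarging $y_1$, there exist $K$, numbers $0<D<D+\delta<y_1$, and a smooth solution $(V_j^0,E_j^0)_{j\leq K}$ of \eqref{eq:flow} with $h=0$, such that
\begin{itemize}
\item $V_j^0$ is odd, $E_j^0$ is even and positive, and $0<V_j^0<1$ for $y>0$;
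\item the velocities coincide on $[0,D]$, and $(V_j^0,E_j^0)=(V_+,E_+/K)$ for $y\geq D+\delta$.
\end{itemize}
Moreover, let $Z^h$ be odd functions, bounded in $C^\infty_{loc}$. Let $(V^h,E^h)$ solve \eqref{eq:single} with $Z=Z^h$ on $[y_1+1,\infty)$ and converge to $(V_+,E_+)$ as $h\to0$. Then for small $h$ the functions $V_j=V^h$, $E_j=E^h/K$ extend to a smooth solution of \eqref{eq:flow} on $[0,\infty)$, with the same parities. This solution converges to $(V_j^0,E_j^0)$ in $C^\infty_{loc}$.
\end{Lem}
\begin{proof}
\emph{The center.} Put $s=y^2$, $V=y\mathsf v$ and $\mathsf E=E(1-V^2)^{-\frac{2}{p-1}}$. For odd $Z$, the system \eqref{eq:single} becomes
\[
2s\,\pa_s\mathsf v+d\,\mathsf v=2\a+s\Phi_1,\qquad\pa_s\mathsf E=h^2\Phi_2,
\]
where $\Phi_1,\Phi_2$ are smooth functions of $(s,\mathsf v,\mathsf E)$. The first equation integrates to
\[
\mathsf v(s)=\frac{2\a}{d}+\frac s2\int_0^1\sigma^{d/2}\Phi_1\big(\sigma s,\mathsf v(\sigma s),\mathsf E(\sigma s)\big)d\sigma.
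\]
By contraction, and by differentiating this formula, there is a unique smooth local solution for each $E(0)>0$. It depends continuously in $C^\infty$ on $E(0)$ and $h^2Z$.

When $h=0$ the velocity $V_-$ of this solution does not depend on $E(0)$. As long as $V_-<\ell^{-1/2}$, its derivative has the sign of $\frac\a b\tanh y-V_-$. This quantity is positive for small $y$, and it stays positive because $\tanh$ is increasing. By \eqref{eq:sub}, $V_-$ is global, $V_-'>0$, and $V_-\to\a/b<\ell^{-1/2}$.

\emph{The position of the shock.} Continue $V_+$ backwards until it reaches $\ell^{-1/2}$ or $y$ reaches $0$. By \eqref{eq:single} and \eqref{eq:sub} we have $V_+'>0$. So $\ell V_-V_+$ has positive derivative. Its limit at the left end of the interval is less than $1$, and its limit at infinity is $\ell\a/b>1$. Hence $\ell V_-V_+=1$ at a unique point $D_0$. We take $y_1>D_0+1$.

\emph{The layer.} The function $w(V)=(\sqrt\ell V-1)/\sqrt V$ is an increasing diffeomorphism from $(0,\infty)$ to $\R$. It satisfies
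\[
w\Big(\frac{1}{\ell V}\Big)=-w(V),\qquad(\ell+1)\Pi=\sum_j\big(2\sqrt\ell+w(V_j)^2\big)J_j.
\]
Choose $K$ so large that $\frac{K}{K-1}w(V_+(D_0))^2<w(1)^2$. Choose smooth functions $\sigma_j:\R\to[-1,1]$, equal to $-1$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, such that at each point at most one of them differs from $\pm1$. For $D$ near $D_0$ and small $\delta>0$, we close the system \eqref{eq:flow} by requiring
\[
w(V_j)=\rho\,\sigma_j\Big(\frac{y-D}{\delta}\Big),\qquad\rho=\Big(\frac{(\ell+1)\Pi-2\sqrt\ell\sum J_j}{\sum\sigma_j^2J_j}\Big)^{1/2}.
\]
It is then a regular system of ordinary differential equations for $(J_1,\dots,J_K,\Pi)$. It reduces to the supersonic branch of \eqref{eq:single} for $y\geq D+\delta$, and to the subsonic branch for $y\leq D$.

Take $h=0$ and solve backwards, starting from $(V_+,E_+/K)$. In the variable $(y-D)/\delta$, the system in the layer is smooth in $(D,\delta)$ up to $\delta=0$. At $\delta=0$ the quantities $J_j$ and $\Pi$ are constant. In this limit $w(V_j)^2\leq\frac{K}{K-1}w(V_+(D))^2$, so $V_j<1$. The common velocity at the left end of the layer is $1/(\ell V_+(D))$.

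The function $1/(\ell V_+(D))-V_-(D)$ has a simple zero at $D_0$. By the implicit function theorem, for small $\delta>0$ the difference between the velocity at the left end and $V_-(D)$ has a simple zero near $D_0$. Fix such a $\delta$ and this zero $D$. On $[0,D]$ the solution has velocity $V_-$, and $E_j$ is proportional to $(1-V_-^2)^{\frac{2}{p-1}}$. This is $(V_j^0,E_j^0)$.

\emph{Stability.} Fix $y_0\in(0,D)$. For small $h$, solve the closed system backwards from $y_1+1$, with the position of the layer as a parameter. Solve \eqref{eq:single} forwards from the center, with $E(0)$ as a parameter. The mismatch of $(V,E)$ at $y_0$ is a continuous function of these two parameters. As $h\to0$ it converges uniformly to the corresponding function for $h=0$. The latter has a nondegenerate zero, because its Jacobian is triangular with nonzero diagonal. By degree theory the mismatch vanishes at parameters which converge to this zero. We continue the ratios $E_j/E$ as constants on $[0,y_0]$. Continuous dependence completes the proof.
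\end{proof}

\section{Construction of the self-similar solution}

\begin{Prop}
\label{prop:ss}
Let $d\geq3$, $p_S(d)<p<p(d)$, $k_0\in\mathbb N$ and $\ep>0$. There exist a defocusing potential $G$ satisfying \eqref{eq:close}, a skew-symmetric matrix $\Lambda$ such that $G$ is invariant under $e^{s\Lambda}$ for all $s$, and a smooth radial solution $\phi_*$ of $\Box\phi=\nabla G(\phi)$ in $\{r<t\}$, such that
\[
\phi_*(e^st,e^sx)=e^{-as}e^{s\Lambda}\phi_*(t,x),\qquad|\phi_*|\sim v^{-b}u^{-\a}.
\]
Moreover $|\pa_v(r^b\phi_*)|\les v^{-1-\ka}u^{\ka-\a}$ when $v/u$ is large.
\end{Prop}

\begin{proof}
The flow of Lemma \ref{lem:shock} is now fixed. We choose $N$ large, then $L$, and finally $h$ small. Put $y_i=y_1+i-1$ for $i=2,3,4$.

\emph{Step 1. The limiting curve.} Define
\[
S^0=\Big(\sum_j\big(1-(V_j^0)^2\big)E_j^0\Big)^{\frac{2}{p+1}},\qquad(\nu_j^0)^2=\frac{(S^0)^{\frac{p-1}{2}}}{1-(V_j^0)^2},\qquad\varpi_j=\frac{E_j^0}{(\nu_j^0)^2S^0}.
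\]
Then $\sum\varpi_j=1$. The functions $\nu_j^0$ and $\varpi_j$ are constant on $[0,D]$. For $y\geq D+\delta$ we have $\nu_j^0=1$ and $\varpi_j=1/K$. A compact neighborhood of the range of the $\nu_j^0$ is the set of values of $\nu$ used in Section 4.1.

Fix a smooth function $\zeta_0$ of $y^2$ such that
\[
\zeta_0(0)=0,\qquad\frac{d\zeta_0}{d(y^2)}>0,\qquad\zeta_0'=\frac{1-V_+^2}{2V_+}\quad\text{for }y\geq y_1.
\]
It is bounded. Put $\zeta=N\zeta_0$ and take an integer $L\geq\zeta(\infty)+4$. Define
\[
R^0_\iota=\Big(\frac{\varpi_jS^0}{2L+1}\Big)^{1/2}A_k(\nu_j^0),\qquad\xi^0_\iota=\frac lL\zeta',\qquad\ga^0_\iota=R^0_\iota e^{-il\zeta/L},
\]
and let $\Theta^0=\sum((R_\iota^{0\prime})^2+(R^0_\iota\xi^0_\iota)^2)$. For $y\geq y_1$ these amplitudes and phases are the limits found in Lemma \ref{lem:outer}.

\emph{Step 2. An admissible curve for small $h$.} Using a fixed cutoff on $[y_1,y_2]$, define $S^h,\Theta^h$ to equal $S^0,\Theta^0$ for $y\leq y_1$ and $S^\out,\Theta^\out$ for $y\geq y_2$. They converge to $S^0,\Theta^0$ in $C^\infty_{loc}$. The function $Z^h=Z[S^h,\Theta^h]$ is smooth and odd, because $\Theta^0$ is even and vanishes at $0$.

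By Lemma \ref{lem:euler}, the pair $(V^\out,E^\out)$ solves \eqref{eq:single} with $Z=Z^h$ for $y\geq y_2$. Let $(V_j,E_j)$ be its extension given by Lemma \ref{lem:shock}. We now build a curve \eqref{eq:polar} with exactly these $V_j$, $E_j$, and with $S=S^h$, $\Theta=\Theta^h$.

For $y\leq y_2$ put
\[
R_\iota=\Big(\frac{\varpi_jS^h}{2L+1}\Big)^{1/2}A_k(\nu_j),\qquad\nu_j^2=\frac{E_j}{\varpi_jS^h}.
\]
By \eqref{eq:packet} this gives the required $S$ and $E_j$. On $[y_2,y_3]$, use a cutoff to interpolate linearly between the square of this expression and $(R^\out_\iota)^2$. This preserves $S$ and $E_j$. The square root is smooth, since both terms are positive for $N-1\leq k\leq N+2$ and both vanish for the other $k$.

For the phases, use the same cutoff to interpolate between $\xi^0_\iota$ and $\xi^\out_\iota$, where we set $\xi^\out_\iota=\xi^0_\iota$ on the vanishing components. In each stream subtract a multiple of $n_k$, so that the orthogonality in \eqref{eq:polar} holds. This changes nothing outside $[y_2,y_3]$. Call the result $\tilde\xi_\iota$, and put
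\[
\xi_\iota=\Big(\frac{\Theta^h-\sum(R_\iota')^2}{\sum R_\iota^2\tilde\xi_\iota^2}\Big)^{1/2}\tilde\xi_\iota.
\]
The numerator and the denominator are even and vanish at $0$. They have the same limit in $C^\infty_{loc}$, a positive multiple of $(\zeta')^2S^0$, which is positive for $y>0$ and vanishes exactly to second order at $0$. So the factor is smooth and even, and tends to $1$ in $C^\infty_{loc}$. For $y\geq y_3$ it equals $1$.

Define $g$ by \eqref{eq:polar} with $\vartheta_\iota(0)=0$. It is smooth and even, and $\F[g]$ is admissible by Lemma \ref{lem:euler}. For $y\geq y_3$ each $g_\iota$ equals $g^\out_\iota$ up to a constant phase. Hence
\begin{equation}
\label{eq:tail}
\F[g]=\nabla G^\out(g)\qquad\text{for }y\geq y_3.
\end{equation}
Multiply $g_\iota$ and $\F[g]_\iota$ by $\exp(ih^{-1}n_k\int_0^yV_j)$, which is the action of an element of $\T^K$. Call the results $\ga^h$ and $F^h$. From \eqref{eq:profile} we get
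\[
\ga^h\to\ga^0,\qquad F^h_\iota\to F^0_\iota:=n_k^2\big(1-(V_j^0)^2\big)\ga^0_\iota,
\]
in $C^\infty$ as functions of $y^2\in[0,y_4^2]$. In particular $F^0$ is admissible along $\ga^0$. By Lemma \ref{lem:outer}, the unit vectors $e^h=\ga^h/|\ga^h|$ converge to $e=\ga^0/|\ga^0|$ uniformly on $[0,\infty)$.

\emph{Step 3. A correction of size $N^{-1}$.} In this step all constants are independent of $N$, $L$ and $M$. Let $G^\out_0$ be $G^\out$ with $h=0$, and let $m_k=1+O(N^{-1})$ be its coefficients. On the unit sphere, all derivatives of $G^\out_0-G_0$ are $O(N^{-1})$. We construct an invariant function $G_1$ of degree $p+1$, with the same bound, such that
\begin{equation}
\label{eq:G1}
\nabla(G^\out_0+G_1)(\ga^0)=F^0.
\end{equation}

Use $\zeta$ as the parameter, and write $z_{jk}=(z_{jkl})_l\in\C^{2L+1}$. Then
\[
e_{jk}=\sqrt{\varpi_j}\,A_k(\nu_j^0)\,\mathbf e(\zeta),\qquad\mathbf e(\zeta)=(2L+1)^{-1/2}\big(e^{-il\zeta/L}\big)_{|l|\leq L}.
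\]
Since $\varpi_j$ and $\nu_j^0$ are constant outside the layer, this formula extends $e$ to $I=[-2,\zeta(\infty)+2]$. By \eqref{eq:packet} and $\zeta=N\zeta_0$, all $\zeta$-derivatives of $e$ are bounded. Furthermore
\[
F^0-\nabla G_0^\out(\ga^0)=|\ga^0|^p\mu e,\qquad(\mu e)_{jk}=\mu_{jk}e_{jk},
\]
where
\[
\mu_{jk}=\frac{n_k^2}{(\nu_j^0)^2}-m_k\Big(\sum_{j',k'}m_{k'}|e_{j'k'}|^2\Big)^{\frac{p-1}{2}}.
\]
Multiply $\mu_{jk}$ by a cutoff in $k-x(\nu_j^0)$ which equals $1$ on $[-2,2]$ and is supported in $(-\frac52,\frac52)$. This does not change $\mu e$. Now at most $5K$ of the $\mu_{jk}$ are nonzero at each point. They are $O(N^{-1})$ together with all their $\zeta$-derivatives, and they all vanish for $y\geq D+\delta$.

Let $\mathcal Q(z)=(z_{jk}\otimes\bar z_{jk})_{j,k}$, with the Hilbert--Schmidt norm. This quadratic map is invariant, and $\|\mathcal Q(z)\|\leq|z|^2$. The curve $\Gamma=\mathcal Q(e)$ has bounded derivatives. At most $4K$ of the $e_{jk}$ are nonzero at each point, and $|I|\leq L$. Hence for $\zeta,\tilde\zeta\in I$,
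\begin{equation}
\label{eq:chord}
\|\Gamma(\zeta)-\Gamma(\tilde\zeta)\|^2\geq\frac{1}{4K}\bigg(1-\Big|\frac{1}{2L+1}\sum_{|l|\leq L}e^{il(\zeta-\tilde\zeta)/L}\Big|^2\bigg)\geq c\min\{1,|\zeta-\tilde\zeta|^2\}.
\end{equation}
So $\Gamma$ has a tubular neighborhood of uniform radius. For $X$ in this tube, the parameter $Y=Y(X)$ of the nearest point is determined away from the ends by $\langle X-\Gamma(Y),\pa_\zeta\Gamma(Y)\rangle=0$. It has uniformly bounded derivatives. Put
\[
\mathsf h=\tfrac{1}{p+1}\langle\mu e,e\rangle,\qquad\mathsf n=\big(\tfrac12\mu_{jk}\,\mathbf e\otimes\bar{\mathbf e}\big)_{j,k},
\]
and cut these off within $-1\leq\zeta\leq0$. With a cutoff $\chi_1$ adapted to the tube and equal to $1$ near $0$, define
\[
H(X)=\chi_1\big(\|X-\Gamma(Y)\|^2\big)\big[\mathsf h(Y)+\langle\mathsf n(Y),X-\Gamma(Y)\rangle\big],\qquad G_1(z)=|z|^{p+1}H\big(\mathcal Q(z/|z|)\big).
\]
All derivatives of $G_1$ on the unit sphere are $O(N^{-1})$.

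The gradient of $z\mapsto\langle\mathsf n,\mathcal Q(z)\rangle$ at $e$ is $\mu e$. For $\zeta\geq0$ the field $\mu e$ is admissible along $e$, so
\[
\pa_\zeta\mathsf h=\langle\mu e,\pa_\zeta e\rangle=\langle\mathsf n,\pa_\zeta\Gamma\rangle.
\]
It follows that $\nabla H(\Gamma)=\mathsf n$. Thus $\nabla G_1(e)$ and $\mu e$ have the same component tangent to the sphere. Their radial components agree by the choice of $\mathsf h$. This proves \eqref{eq:G1}. Also $G_1$ vanishes near the closure of $\{e(y):y\geq y_1\}$.

We now fix $N$ so large that $G_0^\out+G_1$ satisfies \eqref{eq:close} with $\ep/2$.

\emph{Step 4. The exact potential.} The field
\[
\mathsf r^h=|\ga^h|^{-p}\big(F^h-\nabla(G^\out+G_1)(\ga^h)\big)
\]
is admissible along $e^h$. By \eqref{eq:G1} it tends to $0$ in $C^\infty$ as a function of $s=y^2\in[0,y_4^2]$. For small $h$ it vanishes for $y\geq y_3$, by \eqref{eq:tail} and the uniform convergence of $e^h$. Extend $e^h$, with values in the sphere, and $\mathsf r^h$ to $s\geq-s_0$ for a small $s_0>0$. We do this so that the convergence is preserved and $\mathsf r^h=0$ near $-s_0$.

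In each stream of $e(s)$, two consecutive harmonics are nonzero. So $\T^K$ acts freely along this curve. Together with \eqref{eq:chord}, this shows that $(\vartheta,s)\mapsto\vartheta\cdot e(s)$ is an embedding of $\T^K\times[-s_0,y_4^2]$. The same holds for $e^h$ when $h$ is small, with a tubular neighborhood of radius independent of $h$.

For $z$ on the unit sphere and in this tube, let $\vartheta\cdot e^h(s)$ be the nearest point. Put
\[
G_2(z)=\chi_2\big(|z-\vartheta\cdot e^h(s)|^2\big)\Big[\tfrac{1}{p+1}\langle\mathsf r^h(s),e^h(s)\rangle+\langle\vartheta\cdot\mathsf r^h(s),z-\vartheta\cdot e^h(s)\rangle\Big],
\]
with a fixed cutoff $\chi_2$ as before. Extend $G_2$ by zero to the sphere and then by homogeneity. It is smooth and invariant, and it tends to $0$ in $C^\infty$ on the sphere as $h\to0$.

We claim that $\nabla G_2(e^h)=\mathsf r^h$ for $0\leq y\leq y_4$. In the radial direction, and in the directions normal to the embedded manifold, this holds by the definition. Along the orbits of $\T^K$ and along the curve, it holds by the two conditions of admissibility. By \eqref{eq:chord}, the orbits of $\{e(y):y\geq y_4\}$ stay at a positive distance from the part of the manifold with $s\leq y_3^2$. So if $\chi_2$ has small support and $h$ is small, $G_2$ vanishes near $e^h(y)$ for $y\geq y_4$.

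For small $h$, the potential $G=G^\out+G_1+G_2$ therefore satisfies \eqref{eq:close}, and \eqref{eq:profile} holds for all $y\geq0$. We may assume $\ep<\frac{1}{p+1}$, so that $G$ is positive. Define $\phi_*$ by \eqref{eq:ansatz} and put $\Lambda=i\Om/h$. The function $g$ never vanishes. Since $e^{2\tau}=4uv$, $e^{2y}=v/u$ and $v\pa_v=\frac12(\pa_\tau+\pa_y)$, the bounds on $\phi_*$ follow from \eqref{eq:outgoing}.
\end{proof}

\section{Compactly supported data and proof of Theorem \ref{thm:main}}
Let $d=3$ and let $G,\phi_*$ be as in Proposition \ref{prop:ss}. We work with radial functions on $\{0<u\leq v\}$. The operator
\[
\cD H(u,v)=-\int_u^v\int_0^uH(u',v')\,du'dv'
\]
gives $r$ times the solution of $\Box\phi=H/r$ with zero data. Put $\psi_*=r\phi_*$ and $H_*=r\nabla G(\phi_*)$. Since $\ka>\a$, the derivative $\pa_v\psi_*$ tends to $0$ as $u\to0$. Hence $\psi_*=\cD H_*$.

For an exponent $\a<\b<\frac1p$, to be chosen below, define
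\[
\|\Psi\|_X=\sup r^{-1}vu^\b|\Psi|,\qquad\|H\|_Y=\sup v^{p-1}u^{1-\ka+\b}|H|.
\]
The Hessian $P=D^2G(\phi_*)$ satisfies $|P|\les v^{1-p}u^{\ka-1}$. By \eqref{eq:int} and $\b<\ka$,
\begin{equation}
\label{eq:XY}
\|\cD H\|_X\les\|H\|_Y,\qquad\|P\Psi\|_Y\les\sup u^\b|\Psi|\leq\|\Psi\|_X.
\end{equation}

Let $Y_c$ consist of the functions $\one_{\{t<1\}}H$, with $H$ smooth and vanishing near $u=0$ and near $r=0$. For $H\in Y_c$, the function $r^{-1}\cD H$ is a free wave on $\{t\geq1\}$, with smooth radial data compactly supported in $\{r<1\}$ at $t=1$. Let $Y_0$ be the closure of $Y_c$ in $Y$. It contains $\one_{\{t<1\}}H$ whenever $H$ is continuous, vanishes at $r=0$, and satisfies $v^{p-1}u^{1-\ka+\b}|H|\to0$ uniformly as $u\to0$. In particular $\one_{\{t<1\}}H_*\in Y_0$, because $\b>\a$.

We need a standard fact about semigroups; see \cite[Proposition IV.2.12 and Theorem V.3.1]{EN}. Let $T(s)$ be generated by a compact perturbation of the generator of a $C_0$-semigroup of norm at most $e^{\om_0s}$, and let $\om>\om_0$. Then the spectrum of its generator in $\{\operatorname{Re}\lambda\geq\om\}$ consists of finitely many eigenvalues of finite multiplicity. On the complementary spectral subspace, $T(s)$ has growth bound less than $\om$.

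\begin{Lem}
\label{lem:linear}
One can choose $\b\in(\a,\frac1p)$ for which there is a bounded linear map $H\mapsto\Psi=\mathcal SH$, from the elements of $Y$ supported in $\{t\geq1\}$ to $X$, with $\Psi=\cD(P\Psi+H)$. Moreover $H\mapsto\one_{\{t<1\}}P\,\mathcal SH$ is a compact map into $Y_0$.
\end{Lem}
\begin{proof}
Put $s=\log u$, $\xi=v/u$ and $\eta=u^{1+\a}e^{-s\Lambda}\Psi_v$, so that $\Psi=u^{-\a}e^{s\Lambda}\int_1^\xi\eta$. By the self-similarity of $\phi_*$, the equation $\Psi_{uv}=-P\Psi-H$ becomes
\begin{equation}
\label{eq:eta}
\pa_s\eta=(\xi\pa_\xi+1+\a-\Lambda)\eta-P(1,\xi)\int_1^\xi\eta-\tilde H,\qquad\tilde H=u^{2+\a}e^{-s\Lambda}H,
\end{equation}
where $P(1,\xi)$ is the value of $P$ at $u=1$, $v=\xi$.

Fix $\frac1p<\sigma<\ka$ and work in $L^1((1,\infty),\xi^\sigma d\xi)$. The first operator on the right of \eqref{eq:eta} generates the semigroup $\eta\mapsto e^{(1+\a)s}e^{-s\Lambda}\eta(e^s\,\cdot)$, of norm at most $e^{(\a-\sigma)s}$. The second operator is compact, by Helly's theorem and the integrability of $\xi^{\sigma+1-p}$. Choose $\b$ so that the generator of the full semigroup $T(s)$ has no eigenvalue with real part $\a-\b$. Let $\mathsf P$ be the spectral projection for the eigenvalues with larger real part. Define $\mathcal G(s)=T(s)(1-\mathsf P)$ for $s>0$ and $\mathcal G(s)=-T(s)\mathsf P$ for $s<0$. For some $0<\delta<\ka-\sigma$ we have
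\[
\|\mathcal G(s)\|\les e^{(\a-\b)s-2\delta|s|}.
\]

Let $\|H\|_Y\leq1$. Then $|\tilde H|\leq e^{(\a-\b)s}\xi^{1-p}$, and $\xi\geq\frac12e^{-s}$ on the support of $\tilde H$. So $\|\tilde H(s)\|\les e^{(\a-\b)s}\min\{1,e^{\delta s}\}$. The convolution $\eta=-\mathcal G*\tilde H$ is a mild solution of \eqref{eq:eta} with the same bound. Therefore
\begin{equation}
\label{eq:gain}
|\Psi|\les u^{-\b}\min\{1,u^\delta\}.
\end{equation}
Apply Duhamel's formula for the unperturbed semigroup from an initial time tending to $-\infty$. The free term disappears because $\sigma>\b$, and we get $\Psi_v=-\int_0^u(P\Psi+H)du'$. This means $\Psi=\cD(P\Psi+H)$. Now \eqref{eq:XY} and \eqref{eq:gain} give $\|\Psi\|_X\les1$.

The integral equation also bounds the Lipschitz norm of $\Psi$ on $\{t\leq1,\ u\geq\ep\}$ for each $\ep>0$. By \eqref{eq:gain} and the Arzel\`a--Ascoli theorem, the functions $\Psi$ form a precompact set for the norm $\sup_{t\leq1}u^\b|\Psi|$. The last claim follows from \eqref{eq:XY}.
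\end{proof}

\begin{proof}[Proof of part 2 of Theorem \ref{thm:main}]
Let $X_1$ be the space of continuous functions on $\{t\geq1,\ 0<u\leq v\}$ with finite $X$ norm. Define $\Phi:X_1\times Y_0\to X_1$ by
\[
\Phi(\Psi,H)=\Psi-\cD\Big[H+\one_{\{t\geq1\}}r\big(\nabla G(\phi_*+\Psi/r)-\nabla G(\phi_*)\big)\Big].
\]
Since $p\b<1$, and since $v\geq\frac12$ when $t\geq1$, we have
\[
\big\|\cD\big[\one_{\{t\geq1\}}v^{1-p}\max\{u^{-\a},u^{-\b}\}^{p-1}u^{-\b}\big]\big\|_{X_1}<\infty.
\]
Also $|D^2G(z)-D^2G(z')|\les(|z|+|z'|)^{p-2}|z-z'|$. Hence $\Phi$ is of class $C^1$. It vanishes at the origin, where its derivative is
\[
\mathcal L(\Psi,H)=\Psi-\cD\big[H+\one_{\{t\geq1\}}P\Psi\big].
\]

Given $f\in X_1$, let $\Psi_0=\mathcal S(\one_{\{t\geq1\}}Pf)$. Then
\[
\mathcal L\big(f+\Psi_0,\ \one_{\{t<1\}}P\Psi_0\big)=f.
\]
By Lemma \ref{lem:linear}, the second argument depends compactly on $f$. So there is a finite dimensional subspace $Y_1\subset Y_c$ such that every $f$ lies within $\frac12\|f\|$ of the image of an element of $X_1\times Y_1$ of norm at most $C\|f\|$. By iteration, $\mathcal L$ maps $X_1\times Y_1$ onto $X_1$.

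We now use Graves' theorem \cite{Graves}: a map between Banach spaces which differs on a ball from a fixed linear surjection by a map with small Lipschitz constant covers a ball of definite radius around the image of the center. Consequently, for every sufficiently small $H_0\in Y_0$ there are $\Psi\in X_1$ and $H_1\in Y_1$ with $\Phi(\Psi,H_0+H_1)=0$.

Take $H_0=H_c-\one_{\{t<1\}}H_*$, where $H_c\in Y_c$ is close to $\one_{\{t<1\}}H_*$. Then $\phi=\phi_*+\Psi/r$ satisfies
\[
r\phi=\cD(H_c+H_1)+\cD\big[\one_{\{t\geq1\}}r\nabla G(\phi)\big]\qquad\text{for }t\geq1.
\]
Let $\tilde\phi$ be the classical solution whose data at $t=1$ are those of $r^{-1}\cD(H_c+H_1)$. These data are smooth, radial and compactly supported, and $\tilde\phi$ satisfies the same integral equation. On a slab $1\leq t\leq T$, the function $\varrho(u)=\sup_v|\phi-\tilde\phi|$ is $O(u^{-\b})$ and satisfies
\[
\varrho(u)\leq C_T\int_0^u(u')^{-\b(p-1)}\varrho(u')\,du'.
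\]
As $p\b<1$, Gronwall's inequality gives $\tilde\phi=\phi$. We have shown that
\begin{equation}
\label{eq:conv}
|\tilde\phi-\phi_*|\les v^{-1}u^{-\b}\qquad\text{for }t\geq1,\ u>0,
\end{equation}
with $\b>\a$. Since $|\phi_*|\sim v^{-1}u^{-\a}$, a translation in time finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:alld} and Corollary \ref{cor:scattering}}

\begin{proof}[Proof of Theorem \ref{thm:alld}]
For radial solutions, $\psi=r^b\phi$ satisfies
\[
\psi_{uv}=-\mathsf N(\psi),\qquad\mathsf N(\psi)=c_dr^{-2}\psi+r^{-1-\ka}\nabla G(\psi).
\]
Let $\psi_*=r^b\phi_*$. Let $\chi(u)$ be a cutoff which vanishes for $u\leq1$ and equals $1$ for $u\geq\frac32$. We seek $\psi=\chi\psi_*+\Psi$ on $\{t\geq T\}$, with $T$ large and $\Psi=0$ for $u\geq\frac32$. The error
\[
\mathsf R=\chi'\pa_v\psi_*+\mathsf N(\chi\psi_*)-\chi\mathsf N(\psi_*)
\]
is supported in $\{1\leq u\leq\frac32\}$, and it is $O(v^{-1-\ka})$ by Proposition \ref{prop:ss}. On $\{u\leq2,\ t\geq T\}$ we solve
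\[
\Psi(u,v)=-\int_u^2\int_v^\infty\big(\mathsf R+\mathsf N(\chi\psi_*+\Psi)-\mathsf N(\chi\psi_*)\big)dv'du'.
\]
In this region $r\sim v$ and $0\leq2-u\leq v$. We use the norm $\sup v^\ka e^{-B(2-u)/v}|\Psi|$.

The contribution of $\mathsf R$ is bounded independently of $B$ and $T$. The term $c_dr^{-2}\Psi$ defines an operator of norm $O(B^{-1})$, and we fix $B$ large. On a bounded set of $\Psi$, the coefficient $r^{-1-\ka}D^2G$ is bounded by a multiple of $v^{-1-\ka}(\one_{\{u\geq1\}}+v^{-\ka(p-1)})$. So the remaining term has Lipschitz constant $O(T^{-\ka}+T^{1-p\ka})$. Since $p\ka>1$, we have a contraction for large $T$. The iteration preserves the condition $\Psi=0$ for $u\geq\frac32$.

Differentiating the integral equation shows that $\psi\in C^2$, and that $|\psi|+r|\pa\psi|\les r^{-\ka}$ on $\{t=T\}$ for large $r$. The weighted energy at time $T$ is therefore finite for $\ga<1+2\ka=(d-1)(p-1)-1$. The solution equals $\phi_*$ for $u\geq\frac32$. It remains to translate time by $T$.
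\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:scattering}]
Undo the time translations. In both constructions $\phi=\phi_*+o(t^{-a})$ uniformly on $\{r\leq t/2\}$; see \eqref{eq:conv}. So $|\phi|\sim t^{-a}$ there for large $t$, and the critical norm diverges logarithmically.

Choose a scalar function $\varphi\in C_c^\infty(\{|x|<\frac12\})$ with $\int\phi_*(1,x)\varphi(x)dx\neq0$, and put $\varphi_t=t^{a-d}\varphi(x/t)$. By self-similarity, $|\int\phi(t)\varphi_t\,dx|$ has a positive limit. On the other hand, $\varphi_t$ has constant norm in $\dot H^{-s_p}$, and its Fourier transform concentrates at the origin. Its pairing with any free wave with data in $\dot H^{s_p}\times\dot H^{s_p-1}$ therefore tends to $0$. Hence $\phi$ does not scatter in this space.

Finally let $d=3$ and $\frac{1+\sqrt{17}}{2}\leq p<3$. In the coordinates of Section 3, the estimate \eqref{eq:John} gives
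\[
\iint|\phi|^{2(p-1)}dxdt\les\int_1^\infty\int_u^\infty v^{4-2p}u^{-2(p-1)(p-2)}\,dv\,du.
\]
This is finite because $p>\frac52$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} R.~Bieli and N.~Szpak. Large data pointwise decay for defocusing semilinear wave equations. arXiv:1002.3623.

\bibitem{BC} T.~Buckmaster and J.~Chen. Blowup for the defocusing septic complex-valued nonlinear wave equation in $\R^{4+1}$. arXiv:2410.15619.

\bibitem{DR} M.~Dafermos and I.~Rodnianski. A new physical-space approach to decay for the wave equation with applications to black hole spacetimes. In \emph{XVIth International Congress on Mathematical Physics}, pages 421--432. World Sci. Publ., 2010.

\bibitem{EM} D.~Eardley and V.~Moncrief. The global existence of Yang-Mills-Higgs fields in $4$-dimensional Minkowski space. I, II. \emph{Comm. Math. Phys.}, 83:171--191, 193--212, 1982.

\bibitem{EN} K.-J.~Engel and R.~Nagel. \emph{One-parameter semigroups for linear evolution equations}. Graduate Texts in Mathematics 194. Springer, 2000.

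\bibitem{Graves} L.~M.~Graves. Some mapping theorems. \emph{Duke Math. J.}, 17:111--114, 1950.

\bibitem{John} F.~John. Blow-up of solutions of nonlinear wave equations in three space dimensions. \emph{Manuscripta Math.}, 28:235--268, 1979.

\bibitem{Jorgens} K.~J\"orgens. Das Anfangswertproblem im Grossen f\"ur eine Klasse nichtlinearer Wellengleichungen. \emph{Math. Z.}, 77:295--308, 1961.

\bibitem{MRRS} F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel. On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations. \emph{Invent. Math.}, 227:247--413, 2022.

\bibitem{Pecher} H.~Pecher. Decay of solutions of nonlinear wave equations in three space dimensions. \emph{J. Funct. Anal.}, 46:221--229, 1982.

\bibitem{SWZ} F.~Shao, D.~Wei and Z.~Zhang. On blow-up for the supercritical defocusing nonlinear wave equation. arXiv:2405.19674.

\bibitem{Strauss} W.~Strauss. Decay and asymptotics for $\Box u=F(u)$. \emph{J. Funct. Anal.}, 2:409--457, 1968.

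\bibitem{SBCR} N.~Szpak, P.~Bizo\'n, T.~Chmaj and A.~Rostworowski. Linear and nonlinear tails II: exact decay rates in spherical symmetry. arXiv:0712.0493.

\bibitem{Tao} T.~Tao. Finite time blowup for a supercritical defocusing nonlinear wave system. arXiv:1602.08059.

\bibitem{Wahl} W.~von Wahl. Some decay-estimates for nonlinear wave equations. \emph{J. Funct. Anal.}, 9:490--495, 1972.

\bibitem{WY} D.~Wei and S.~Yang. On the defocusing semilinear wave equations in three space dimension with small power. arXiv:2104.11419.

\bibitem{Yang1} S.~Yang. Pointwise decay for semilinear wave equations in $\R^{1+3}$. arXiv:1908.00607.

\bibitem{Yang2} S.~Yang. Global behaviors of defocusing semilinear wave equations. arXiv:1908.00606.

\end{thebibliography}

\end{document}
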